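\documentclass{article}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{Tight Lower Bounds on the Bayesian Risk\\ of Interactive Protocols via Fisher Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Bayesian risk of distributed linear regression in dimension $d$ when the processors may exchange \emph{arbitrary} messages, subject only to a budget of $b$ bits and a given number of rounds. For a Gaussian prior, any number of processors and any order of speaking, the risk is asymptotically equal to that of expectation propagation throughout the range $d\ll b\ll d^2$. For a large class of other priors and many processors, the risk after $t$ rounds equals that of $t$ iterations of Approximate Message Passing (AMP). The lower bounds come from a Strong Data-Processing Inequality for the Fisher information of a transcript. Three consequences follow, with no restriction on computation. Two parties who solve a least-squares problem of condition number $\kappa$ to accuracy $\varepsilon\le1/\kappa$ need $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds or $\mathrm{poly}(\varepsilon)\,d^2$ bits. For Gaussian data, stochastic gradient descent has asymptotically the least risk among all single-pass algorithms with $o(d^2)$ memory. Finally, no algorithm with $o(d^2)$ memory and a bounded number of passes beats AMP, even when the Bayes estimator is almost exact.
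\end{abstract}

\tableofcontents

\section{Introduction}
Several processors hold samples from a model with an unknown parameter $W$, and they communicate in order to estimate it. How small can the Bayesian risk be? Xu and Raginsky~\cite{XR} bounded it from below by means of Mutual Information and Strong Data-Processing Inequalities (SDPIs). Esposito, Vandenbroucque and Gastpar~\cite{EVG} extended the approach to a wide range of information measures. They also noted that most of these measures lack a chain rule, which obstructs their use in distributed problems.

Such bounds compare the number of bits sent with the information required about $W$. For $W\in\R^d$ they cease to reflect the communication constraint once messages are much longer than $d$ bits. Yet this is where practical algorithms operate: they exchange a few vectors per round, but no $d\times d$ matrices. The scarce resource is then the number of rounds, and the tight multi-round lower bounds we are aware of assume that the messages are gradients or have a similar algebraic form.

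We remove this assumption for linear regression, and we compute the risk exactly. The simplest instance has two processors, each of which observes a noisy projection of a Gaussian vector $W$ on its own random subspace of dimension $d/2$. The best protocol with $t$ rounds and $d\ll b\ll d^2$ bits has asymptotic risk
\begin{equation}\label{eq:two}
 \frac1{\sqrt\kappa}\cdot\frac{1+q^{2t+1}}{1-q^{2t+1}},\qquad q=\frac{\sqrt\kappa-1}{\sqrt\kappa+1},
\end{equation}
where $\kappa$ is the limiting condition number of the posterior covariance. The convergence factor $q$ of the Chebyshev and conjugate gradient methods is therefore an information-theoretic limit. The proofs rest on two facts:
\begin{enumerate}
\item the Fisher information of a transcript is a sum of contributions of the processors, and a contribution changes only when its processor speaks;
\item with $o(d^2)$ bits, the contribution of each processor is at most an explicit function of the contributions of the others.
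\end{enumerate}
The first is a standard chain rule. The second is the new inequality of this paper.

\subsection{Overview of the document}
\begin{itemize}
\item Section~\ref{sec:prelim} defines the Fisher information of a transcript and states three lemmas.
\item Section~\ref{sec:main} gives the risk for the Gaussian prior (Theorem~\ref{thm:gauss}), the underlying SDPI (Proposition~\ref{prop:sdpi}) and the risk for other priors (Theorem~\ref{thm:amp}).
\item Section~\ref{sec:ex} applies these results to the round complexity of least squares, to single-pass learning and to the recovery of a nearly binary signal.
\end{itemize}
All proofs are in the appendices.

\subsection{Related Work}
Lower bounds for estimation under communication constraints include \cite{ZDJW,Shamir,BGMNW,XR,EVG}; see \cite{Esposito} for recent bounds via information measures in the non-interactive setting. Barnes, Han and \"Ozg\"ur~\cite{BHO} combine the Fisher information of a transcript with the van Trees inequality, as we do, but they bound it by the number of bits.

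Arjevani and Shamir~\cite{AS} proved that distributed optimisation needs $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds, under a structural assumption on the vectors a processor can compute. Their bound for unrestricted subquadratic messages covers one round. Lower bounds for matrix-vector queries appear in~\cite{SER,BHSW}. Celentano, Montanari and Wu~\cite{CMW} proved that AMP is optimal among general first-order methods, which alternate matrix-vector products with coordinatewise maps.

For unrestricted algorithms, Sharan, Sidford and Valiant~\cite{SSV} showed that regression with subquadratic memory needs $\Omega(d\log\log(1/\varepsilon))$ samples, even with exponentially small noise. Quadratic lower bounds for one pass and for exact solutions are in~\cite{DKS,VWW}, and Dudeja and Hsu~\cite{DH} proved memory trade-offs for tensor PCA. Appendix~\ref{app:comp} continues this comparison.

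\subsection{Problem Setting}
The parameter $W\in\R^d$ has independent coordinates with a common law $\pi$ of mean $0$ and variance $1$. Processor $j\in[m]$ observes $X_j=(A_j,y_j)$, where
\[
 y_j=A_jW+\sigma z_j,\qquad A_j=\Lambda_jO_j,\qquad \sigma>0 .
\]
Here $\Lambda_j$ is a publicly known matrix with $d$ columns, $O_j$ is a Haar orthogonal matrix, $z_j$ is standard Gaussian, and all these variables are independent. Put $H_j=A_j^\top A_j/\sigma^2$. Its eigenvalues are public and its eigenvectors are private. In the \emph{Gaussian design}, $A_j$ is $n\times d$ with independent $N(0,1/d)$ entries. This is obtained by drawing $\Lambda_j$ from that same law.

A \emph{schedule} is a sequence of sets $\mathcal A_1,\dots,\mathcal A_t\subseteq[m]$, with $t\ge1$. In round $s$, each $j\in\mathcal A_s$ broadcasts a binary string of prescribed length. The string is any measurable function of $X_j$ and of the transcript $M^{s-1}$ of the earlier rounds. Each processor sends at most $b\ge1$ bits in total. The Bayesian risk is
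\[
 R_B=\inf\ \frac1d\,\E\big|W-\hat W(M^t)\big|^2 ,
\]
where $|\cdot|$ is the Euclidean norm and the infimum is over protocols and estimators. Randomisation does not lower $R_B$, since the random seed can be fixed.

The \emph{parallel} schedule has $\mathcal A_s=[m]$. The \emph{sequential} schedule, used in the ``Hide-and-Seek'' problem \cite{Shamir,EVG}, has $\mathcal A_s=\{s\}$ and $t=m$. Consider also a streaming algorithm that reads the rows $p$ times, keeps $b_0$ bits between rows, and computes its output from its final state. Cutting the stream into any number $m$ of blocks turns it into a protocol that repeats the sequential schedule $p$ times, with $b=pb_0$.

\section{Preliminaries}\label{sec:prelim}
For a random vector $V$ we write $\|V\|^2=\frac1d\E|V|^2$. A prior $\pi$ is \emph{regular} if it has a density $e^{\ell}$ with $\ell\in C^2$, and both $\ell''(w)$ and $\ell'(w)+c_0w$ are bounded for some $c_0>0$. The Gaussian law is regular, and so is the convolution of any compactly supported law with a Gaussian of arbitrarily small variance. Scalar functions act on vectors coordinatewise. In this section $\pi$ is regular, $d\ge4$, and $\|H_j\|_\op\le L$ for all $j$, where $L\ge1$. The lemmas are proved in Appendix~\ref{app:prelim}.

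\subsection{Conditioning}
As in~\cite{XR,EVG}, we give the estimator an auxiliary variable $U$, which can only decrease the risk. Fix $0\le\delta\le1/(2L)$ and generate the noise as
\[
 \sigma z_j=A_j\xi_j+\zeta_j,\qquad \xi_j\sim N(0,\delta I),\qquad \zeta_j\sim N(0,\sigma^2I-\delta A_jA_j^\top),
\]
all independent given $W$ and the designs. Let $U=(\xi_j,\Lambda_j)_{j\in[m]}$. Denote by $P^\delta_{j,x}$ the law of $X_j$ when $\Lambda_j$ is fixed and $y_j\sim N(A_jx,\sigma^2I-\delta A_jA_j^\top)$. Given $(W,U)$, the $X_j$ are independent with laws $P^\delta_{j,W+\xi_j}$. The score of $X_j$ is
\[
 R_j=A_j^\top(\sigma^2I-\delta A_jA_j^\top)^{-1}\big(y_j-A_j(W+\xi_j)\big).
\]
The symbol $\nabla$ denotes differentiation in $W$ with the data, the transcript and $U$ held fixed. Thus $\nabla R_j=-\tilde H_j$, where
\[
 \tilde H_j=H_j(I-\delta H_j)^{-1}\preceq(1+2\delta L)H_j\preceq 2LI ,
\]
and $R_j\sim N(0,\tilde H_j)$ given $(W,U,A_j)$.

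\subsection{Fisher Information of a Transcript}
By a transcript $M$ we mean either some $M^s$, or $M^{s-1}$ followed by one message of round $s$. For a value $\omega$ of $M$, let $\mathcal R_j(\omega)$ be the set of inputs on which processor $j$ sends its messages in $\omega$ when shown the preceding rounds of $\omega$. Then $\{M=\omega\}=\bigcap_j\{X_j\in\mathcal R_j(\omega)\}$. Define
\[
 f^\delta_j(x;\omega)=P^\delta_{j,x}(\mathcal R_j(\omega)),\qquad
 S_j=\nabla\log f^\delta_j(W+\xi_j;M),\qquad J_j=\|S_j\|^2 .
\]
Put $S=\sum_jS_j$ and $S_{-j}=S-S_j$. A superscript $s$ refers to the transcript $M^s$. By construction, $S_j$ does not change when other processors speak.

\begin{lemma}\label{lem:score}
The following hold for every transcript $M$.
\begin{enumerate}
\item[(a)] $S_j=\E[R_j\mid W,U,M]$. The vectors $W,S_1,\dots,S_m$ are orthogonal in $L^2$, and $\E\tr\nabla S_j=-dJ_j$.
\item[(b)] Let $M$ extend $M^s$, and put $\Delta_k=S_k-S_k^s$. The $\Delta_k$ are orthogonal to each other and to all square-integrable functions of $(W,U,M^s)$. Moreover, $\Delta=\sum_{k\ne j}\Delta_k$ satisfies $\E[\Delta\Delta^\top+\nabla\Delta\mid W,U,M^s,X_j]=0$.
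\item[(c)] Let $\Phi$ be a vector field that is $C^1$ in $W$, with $\Phi$ and $\nabla\Phi$ square-integrable. Then
\begin{align}
 \E\langle\ell'(W)+S,\Phi\rangle&=-\E\tr\nabla\Phi&&\text{if }\Phi=\Phi(W,U,M),\label{eq:ibp1}\\
 \E\langle\ell'(W)+S_{-j}+R_j,\Phi\rangle&=-\E\tr\nabla\Phi&&\text{if }\Phi=\Phi(W,U,M,X_j).\label{eq:ibp2}
\end{align}
\end{enumerate}
\end{lemma}

\subsection{Variational Representations and Functional Inequalities}
The bit budget enters only through the next lemma, which follows from the Donsker--Varadhan representation. It says that a short transcript reveals little about the eigenvectors of $H_j$.

\begin{lemma}\label{lem:dec}
Let $K=O_j^\top K_0O_j$, where $K_0$ is symmetric, depends only on $\Lambda_j$, and satisfies $\|K_0\|_\op\le k$. For every $d\times d$ matrix $G=G(W,U,M)$,
\[
 \Big|\E\tr\Big[\Big(K-\frac{\tr K}{d}I\Big)G\Big]\Big|\le7k\sqrt{b/d}\,\big(\E\|G\|_F^2\big)^{1/2}.
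\]
\end{lemma}

We will take $G$ to be a sum of the matrices $\nabla S_j$. A priori, these may have one eigenvalue of order $d$, which would make the lemma useless. The purpose of $U$ is to exclude this.

\begin{lemma}\label{lem:pin}
For every protocol and every $0<\delta_0\le1/(2L)$ there is a $\delta\in(0,\delta_0)$ such that
\[
 \sum_{s=1}^t\sum_{j=1}^m\E\|\nabla S_j^s\|_F^2\le\frac{2mtLd}{\delta_0}.
\]
\end{lemma}

\section{Main Results: Lower Bounds on the Risk}\label{sec:main}
Let the $\Lambda_j$ be deterministic, and for $a>0$ put
\[
 \mu_j(a)=\frac1d\tr(aI+H_j)^{-1},\qquad \Psi_j(a)=\frac1{\mu_j(a)}-a .
\]
Given a schedule, start from $p_j^0=0$ and define
\begin{equation}\label{eq:rec}
 p_j^s=\begin{cases}\Psi_j\big(1+\sum_{k\ne j}p_k^{s-1}\big)&\text{if }j\in\mathcal A_s,\\ p_j^{s-1}&\text{otherwise,}\end{cases}
 \qquad r_s=\frac1{1+\sum_jp_j^s}.
\end{equation}

\begin{theorem}\label{thm:gauss}
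Let $\pi=N(0,1)$, $d\ge4$, and $\|H_j\|_\op\le L$ with $L\ge1$. For every $m$, every schedule and every $b$,
\begin{equation}\label{eq:main}
 R_B\ge r_t\Big(1-72L^2(mt)^{4/3}\big(b/d^2\big)^{1/3}\Big).
\end{equation}
Moreover, fix $m$, $L$ and the schedule, and let $d\to\infty$ with $b/d\to\infty$ and $b/d^2\to0$. Then $R_B-r_t\to0$.
\end{theorem}

The proof is in Appendix~\ref{app:gauss}. The matching protocol is expectation propagation~\cite{Minka,VAMP}, in which every message is a single quantised vector.

\begin{remark}[The range of $b$]
Neither end of the range can be moved. If $b=o(d)$, the risk tends to $1$ by the rate-distortion bound. If $b/d^2\to\infty$, each processor can send $H_j$ and $A_j^\top y_j/\sigma^2$ with vanishing error, so that one parallel round attains the centralised risk. Between these scales, additional bits have asymptotically no value.
\end{remark}

\subsection{A Strong Data-Processing Inequality}
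Ordinary data processing gives $J_j\le\frac1d\tr\tilde H_j$. For $\delta=0$ this says that $a+J_j$ is at most the arithmetic mean of the eigenvalues of $aI+H_j$. With subquadratic communication, the arithmetic mean can be replaced by the harmonic mean, provided that $a$ is the information supplied by the prior and by the other processors.

\begin{proposition}\label{prop:sdpi}
Under the assumptions of~\eqref{eq:main}, let $M$ be any transcript and put $\Gamma=\sum_k(\E\|\nabla S_k\|_F^2)^{1/2}$. Then, for every $j$,
\[
 J_j\le(1+2\delta L)\,\Psi_j\Big(1+\sum_{k\ne j}J_k\Big)+105L^2\,\Gamma\sqrt{b/d^3}.
\]
\end{proposition}

The proof is in Appendix~\ref{app:sdpi}. If $H_j$ has rank $\beta d$ with $\beta<1$, then $\Psi_j(a)\le\frac\beta{1-\beta}a$, whatever the noise level. Up to the error terms, such a processor can only multiply the information available to it by $1/(1-\beta)$.

\subsection{Other Priors}
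Let $\mmse(\gamma)$ be the least mean square error in estimating $W_1\sim\pi$ from $\gamma W_1+\sqrt\gamma Z$, where $Z\sim N(0,1)$ is independent of $W_1$. For $\alpha>0$, the state evolution of Bayesian AMP~\cite{BM} is
\[
 \gamma_0=0,\qquad v_t=\mmse(\gamma_t),\qquad\gamma_{t+1}=\frac\alpha{\sigma^2+v_t}.
\]
The sequence $\gamma_t$ is non-decreasing and bounded, so $v_t$ decreases to a limit $v_\infty$.

\begin{theorem}\label{thm:amp}
Fix a regular prior $\pi$ and $\alpha,\sigma>0$. Consider the Gaussian design with $N$ rows in total, where $N/d\to\alpha$.
\begin{enumerate}
\item[(i)] Let the rows be divided equally among $m$ processors. For $t$ parallel rounds, $b/d\to\infty$ and $b/d^2\to0$,
\[
 \lim_{m\to\infty}\ \limsup_{d\to\infty}\ |R_B-v_t|=0 .
\]
\item[(ii)] Every streaming algorithm with a bounded number of passes and $o(d^2)$ bits of memory has risk at least $v_\infty-o(1)$.
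\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:amp}. Part (ii) is tight, because AMP attains $v_t$ with $t$ passes and $O(d\log d)$ bits. The van Trees inequality is not tight for these priors, so an additional idea is needed. We let the processors run AMP alongside their own protocol, and we show that the remaining messages add almost no Fisher information. The posterior score is then close to that of a scalar Gaussian channel.

\section{Examples of application}\label{sec:ex}
The computations for this section are in Appendix~\ref{app:ex}.

\subsection{Round Complexity of Least Squares}
\begin{example}\label{ex:two}
Let $\pi=N(0,1)$, $m=2$, $d=2n\ge4$ and $\Lambda_1=\Lambda_2=[\,I_n\ \ 0\,]$. Given $\kappa\ge3$, let $\sigma^{-2}=L=(\kappa-1)/2$.
\end{example}
The posterior mean $w^\star$ minimises the quadratic $\frac12|w|^2+\frac L2\sum_j|y_j-A_jw|^2$, whose Hessian has spectrum in $[1,\kappa]$. Note that $\E|w^\star|^2\le d$.

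\begin{corollary}\label{cor:two}
In Example~\ref{ex:two} with $t$ parallel rounds, $r_t$ is given by~\eqref{eq:two}, and every protocol satisfies
\begin{equation}\label{eq:opt}
 \frac1d\E|\hat W-w^\star|^2\ge\frac{2q^{2t+1}}{\sqrt\kappa}-50\kappa^2t^{4/3}\big(b/d^2\big)^{1/3}.
\end{equation}
In particular, if $0<\varepsilon\le1/\kappa$ and $\E|\hat W-w^\star|^2\le\varepsilon^2d$, then
\[
 t\ge\tfrac16\sqrt\kappa\,\log(1/\varepsilon)\qquad\text{or}\qquad b\ge50^{-3}\varepsilon^{16}d^2 .
\]
A streaming algorithm with this accuracy needs $\frac1{12}\sqrt\kappa\log(1/\varepsilon)$ passes or $50^{-3}\varepsilon^{17}d^2$ bits of memory.
\end{corollary}

The Chebyshev iteration exchanges one gradient per round and achieves $|\hat W-w^\star|\le2q^t|w^\star|$, so the factor $q$ cannot be improved. The corollary is non-asymptotic. For each fixed $c\in(0,1)$, it shows that protocols with $d^{2-c}$ bits need polynomially many rounds on polynomially conditioned problems.

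\subsection{Gaussian Prior and a Single Pass}
\begin{corollary}\label{cor:sgd}
Let $\pi=N(0,1)$, and consider the Gaussian design with $N/d\to\alpha$ and fixed $\sigma$. If $d\log^2d\le b_0=o(d^2)$, the least risk of a single-pass algorithm with $b_0$ bits of memory converges to the solution $v\in(0,1)$ of
\begin{equation}\label{eq:sgd}
 \log\frac1v+\sigma^2\Big(\frac1v-1\Big)=\alpha .
\end{equation}
It is attained by stochastic gradient descent with deterministic step sizes.
\end{corollary}

Hence the risk exceeds $e^{-\alpha}$ at every noise level. With unlimited memory and $\alpha>1$, it tends to zero with $\sigma$.

\subsection{A Nearly Binary Signal}
For many priors $v_\infty$ exceeds the centralised risk. This gap is usually attributed to computational hardness~\cite{CMW}. Theorem~\ref{thm:amp} shows that limited communication or memory produces the same gap, even with unlimited computation.

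\begin{corollary}\label{cor:hard}
Let $\pi$ be the law of $\sqrt{1-\nu^2}\,\chi+\nu Z$, where $\chi$ is a uniform sign and $0<\nu\le1/4$. Let $\alpha=1/4$. The centralised risk is at most $C(\nu^2+\sigma^2)+o(1)$, where $C$ is an absolute constant. Every streaming algorithm with a bounded number of passes and $o(d^2)$ memory has risk at least $1/2-o(1)$.
\end{corollary}

\appendix
\section{Comparison with similar approaches}\label{app:comp}
The bounds in \cite{XR,EVG,BHO} control the information in a transcript through its length. In the setting of Theorem~\ref{thm:gauss} with $b/d\to\infty$, gradient descent with a slowly growing number of rounds attains the centralised risk. No bound that ignores the number of rounds can therefore give Theorem~\ref{thm:gauss}.

The idea of controlling the growth of information one round at a time is present in \cite{SER,CMW}, for restricted classes of algorithms. Lemma~\ref{lem:pin} is a variant of the pinning and stochastic localisation arguments of \cite{Montanari,Eldan}. Enlarging a transcript in order to control conditional covariances is also used in~\cite{GSTW}. The protocols that attain our bounds and their state evolutions are known, or are direct adaptations of known ones \cite{Minka,VAMP,BM,MKTZ}. The contribution of this paper is the converse.

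Our results have the following limitations. They require $\sigma>0$, and the polynomial factors in~\eqref{eq:main} are not optimised. Theorem~\ref{thm:amp} assumes a regular prior and a bounded number of rounds or passes. Corollary~\ref{cor:two} concerns repeated passes over a fixed data set. It does not settle the conjecture of~\cite{SSV} on the role of the condition number for streams of independent samples.

\section{Proofs for Section~\ref{sec:prelim}}\label{app:prelim}
All arguments in this appendix hold conditionally on the $\Lambda_j$ and can then be averaged.

\subsection{Proof of Lemma~\ref{lem:score}}
\begin{proof}
The laws $P^\delta_{j,x}$, $x\in\R^d$, are mutually absolutely continuous. After discarding the values of $M$ that have probability zero, each $f_j^\delta$ is therefore positive. Given $(W,U,M)$, the law of $X_j$ is $P^\delta_{j,W+\xi_j}$ conditioned on $\mathcal R_j(M)$. Differentiation under the integral sign gives
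\[
 S_j=\E[R_j\mid W,U,M],\qquad\nabla S_j=\Cov(R_j\mid W,U,M)-\E[\tilde H_j\mid W,U,M].
\]
In particular, both have moments of all orders.

Fix a value $\omega'$ of $M^s$. For all $x_1,\dots,x_m\in\R^d$,
\[
 \sum_\omega\prod_k\frac{f_k^\delta(x_k;\omega)}{f_k^\delta(x_k;\omega')}=1,
\]
where the finite sum is over the continuations of $\omega'$. Indeed, the summands are conditional probabilities when the $X_k\sim P^\delta_{k,x_k}$ are independent. Differentiate once and twice, and put $x_k=W+\xi_k$. Conditionally on $(W,U,M^s)$, the quantities $\Delta_k$, $\Delta_k\Delta_l^\top$ for $k\ne l$, and $\Delta_k\Delta_k^\top+\nabla\Delta_k$ all have mean zero. This gives the orthogonality in (b), and $s=0$ gives the rest of (a).

If $X_j$ is also fixed, the same identity holds with the product over $k\ne j$ and the sum over those $\omega$ for which $X_j\in\mathcal R_j(\omega)$. Differentiating it twice in $W$ completes (b).

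The conditional density of $W$ given $(U,M)$ has logarithmic gradient $\ell'(W)+S$. Given $(U,M,X_j)$, the factor $f_j^\delta$ is replaced by the likelihood of $X_j$, so $S_j$ is replaced by $R_j$. Part (c) is integration by parts against these densities. It is justified by inserting smooth cut-offs and applying dominated convergence.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:dec}}
\begin{proof}
The matrix $O_j$ is independent of $(W,U,(X_l)_{l\ne j})$. Given these variables, $M$ takes at most $2^b$ values. Hence $I(O_j;W,U,M)\le b\log2$.

We use the concentration inequality $\log\E e^{F-\E F}\le2\,\mathrm{Lip}(F)^2/(d-2)$ for Haar measure on $SO(d)$ with the Frobenius distance \cite[Chapter~5]{Meckes}. The law of $K$ is unchanged if $O_j$ is restricted to $SO(d)$, and $\E K=\frac{\tr K}dI$. For fixed $G$, the function $O\mapsto\tr(O^\top K_0OG)$ is $2k\|G\|_F$-Lipschitz. Apply the Donsker--Varadhan inequality to the conditional law of $O_j$ given $(W,U,M)$, and average. For every real $\lambda$,
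\[
 \lambda\,\E\tr\Big[\Big(K-\frac{\tr K}dI\Big)G\Big]\le b\log2+\frac{8\lambda^2k^2}{d-2}\,\E\|G\|_F^2 .
\]
Optimise over $\lambda$, and use $32\log2/(d-2)\le49/d$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:pin}}
\begin{proof}
Fix $s$, $j$ and a value $\omega$ of $M^s$, and write $f(\delta,x)=f_j^\delta(x;\omega)$. Let $\xi(\delta)$ be a standard Brownian motion in $\R^d$. Then $f(\delta,x)=\E f(\delta_0,x+\xi(\delta_0-\delta))$, so $\mathcal Lf=0$ for $\mathcal L=\partial_\delta+\frac12\sum_i\partial_{x_i}^2$. Direct differentiation gives
\[
 \mathcal L\,\frac{|\nabla f|^2}f=f\,\|\nabla^2\log f\|_F^2 .
\]
By Cauchy--Schwarz, $0\le|\nabla f|^2/f\le\tr\tilde H_j\le2Ld$. It\^o's formula and localisation therefore give, for every $w$,
\[
 \int_0^{\delta_0}\E\big[f\|\nabla^2\log f\|_F^2\big](\delta,w+\xi(\delta))\,d\delta\le\E\Big[\frac{|\nabla f|^2}f\Big](\delta_0,w+\xi(\delta_0)).
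\]
Multiply by $\prod_{k\ne j}f_k^0(w;\omega)$, which equals $\prod_{k\ne j}\E f_k^\delta(w+\xi(\delta);\omega)$ for every $\delta$. Sum over $\omega$ and average over $w\sim\pi^{\otimes d}$. The left side becomes $\int_0^{\delta_0}\E\|\nabla S_j^s\|_F^2\,d\delta$. The right side becomes $\E|S_j^s|^2$ at $\delta=\delta_0$, which is at most $\E|R_j|^2\le2Ld$. Finally, sum over $s$ and $j$, and choose a $\delta$ at which the integrand is at most its average.
\end{proof}

\section{Proofs for Section~\ref{sec:main}}
\subsection{Proof of Proposition~\ref{prop:sdpi}}\label{app:sdpi}
\begin{proof}
Write $\Psi(a;H)$ for the function $\Psi_j$ built from a matrix $H\succeq0$. It is non-negative, non-decreasing in $H$, and homogeneous of degree one in $(a,H)$. It is also non-decreasing in $a$, because $\frac1d\tr(aI+H)^{-2}\ge(\frac1d\tr(aI+H)^{-1})^2$. Hence
\begin{equation}\label{eq:hom}
 \Psi(ca;H)\le c\,\Psi(a;H),\qquad\Psi(a;cH)\le c\,\Psi(a;H)\qquad(c\ge1).
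\end{equation}

Put $a=1+\sum_{k\ne j}J_k$, $\mu=\frac1d\tr(aI+\tilde H_j)^{-1}$ and $B=(aI+\tilde H_j)^{-1}/\mu$. Then $\tr B=d$ and $\|B\|_\op\le(a+2L)/a\le3L$. Let $e=\Gamma\sqrt{b/d}$. We compare the two posterior scores
\[
 T=-W+S,\qquad V=-W+S_{-j}+R_j .
\]
By Lemma~\ref{lem:score}(a), $\E|T|^2=d(a+J_j)$. Apply~\eqref{eq:ibp2} with $\Phi=B^2V$, then Lemma~\ref{lem:dec} with $K=B^2$, and then $\E\tr\nabla S_{-j}=-d(a-1)$. This gives
\begin{align*}
 \E|BV|^2&=\tr\big(B^2(I+\tilde H_j)\big)-\E\tr(B^2\nabla S_{-j})\\
 &\le\tr\big(B^2(aI+\tilde H_j)\big)+63L^2e=\frac d\mu+63L^2e .
\end{align*}
The same steps with $\Phi=BT$ and $K=B$ give
\[
 \E\langle BV,T\rangle=\tr B-\E\tr(B\nabla S)\ge d(a+J_j)-21Le .
\]
Consequently,
\[
 0\le\E|BV-T|^2\le\frac d\mu-d(a+J_j)+105L^2e .
\]
Thus $J_j\le\Psi(a;\tilde H_j)+105L^2e/d$, and \eqref{eq:hom} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gauss}}\label{app:gauss}
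\begin{proof}
\emph{Lower bound.} Put $\theta=36L^2(m^4tb/d^2)^{1/3}$. The claim is that $R_B\ge(1-2t\theta)r_t$, so we may assume $\theta\le1$. Choose $\delta$ by Lemma~\ref{lem:pin} with $\delta_0=\theta/(2L)$.

For $j\in\mathcal A_s$, apply Proposition~\ref{prop:sdpi} to $M^{s-1}$ followed by the message of $j$. This transcript has scores $S_j^s$ and $S_k^{s-1}$, $k\ne j$. By Cauchy--Schwarz, $\Gamma\le2mL\sqrt{td/\theta}$. The error term is then at most $210mL^3\sqrt{tb/\theta}/d\le\theta/m$, so
\[
 J_j^s\le(1+\theta)\,\Psi_j\Big(1+\sum_{k\ne j}J_k^{s-1}\Big)+\frac\theta m .
\]
We claim that $J_j^s\le(1+\theta)^{2s}p_j^s+\theta/m$ for all $j$ and $s$. If this holds for $s-1$, the argument of $\Psi_j$ above is at most $(1+\theta)^{2s-1}(1+\sum_{k\ne j}p_k^{s-1})$. By~\eqref{eq:hom}, the claim follows for $j\in\mathcal A_s$. For the other $j$, neither $J_j$ nor $p_j$ changes. Therefore
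\[
 \|-W+S^t\|^2=1+\sum_jJ_j^t\le(1+\theta)^{2t}/r_t .
\]
By~\eqref{eq:ibp1}, $\E\langle-W+S^t,\hat W-W\rangle=d$. Cauchy--Schwarz, which here is the van Trees inequality, gives $\|\hat W-W\|^2\ge(1+\theta)^{-2t}r_t\ge(1-2t\theta)r_t$.

\emph{Upper bound.} Take $\delta=0$, and first allow real-valued messages. Each processor maintains a public vector $u_j$, initially zero. When $j$ speaks in round $s$, it computes $a=1+\sum_{k\ne j}p_k^{s-1}$, $c=\sum_{k\ne j}u_k$ and $B=(aI+H_j)^{-1}/\mu_j(a)$, and it replaces $u_j$ by
\[
 B\big(c+A_j^\top y_j/\sigma^2\big)-c .
\]
The estimate is $\hat W=r_t\sum_ju_j$. Put $\rho_j=u_j-p_jW$, with the current value of $p_j$. Since $A_j^\top y_j/\sigma^2=H_jW+R_j$, the update and the final error are
\begin{equation}\label{eq:ep}
 \rho_j\leftarrow(B-I)\Big(-W+\sum_{k\ne j}\rho_k\Big)+BR_j,\qquad\hat W-W=r_t\Big(-W+\sum_j\rho_j\Big).
\end{equation}

Write $R_j=H_j^{1/2}G_j$ and $W=G_0$, where the $G_l$ are independent standard Gaussian vectors, independent of the $H_j$. Then $\rho_j=\sum_{l=0}^mE_{jl}G_l$, where each $E_{jl}$ is a polynomial in continuous functions of $H_1,\dots,H_m$. Inner products of such vectors are sums of terms $\frac1d\E\tr(E^\top E')$. Passing to a subsequence, we may assume that the spectral distribution of each $H_j$ converges. The $H_j$ are then asymptotically free~\cite{CS}.

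Call a \emph{word} a non-empty product of traceless functions of $H_{j_1},\dots,H_{j_r}$ in which neighbouring indices differ. Freeness has two consequences in the limit. A word is orthogonal to $I$ and to every word with a different index sequence. The inner product of two words with the same index sequence is the product of the inner products of their factors.

Since $\tr(B-I)=0$, induction on~\eqref{eq:ep} shows that $E_{jl}$ is a combination of words beginning with the index $j$, plus a multiple of $I$ if $l=j$. Hence $W,\rho_1,\dots,\rho_m$ are asymptotically orthogonal. So are the two terms in the update, because in the first of them the coefficient of $G_j$ contains only words of length at least two. It follows by induction that, after the update,
\[
 \|\rho_j\|^2=\frac ad\tr\big[(B-I)^2\big]+\frac1d\tr(B^2H_j)+o(1)=\Psi_j(a)+o(1)=p_j^s+o(1).
\]
Thus $\|\hat W-W\|^2=r_t+o(1)$.

\emph{Quantisation.} Let $\mathsf Q_\epsilon$ map to the nearest point of an $\epsilon\sqrt d$-net, containing $0$, of the ball of radius $\sqrt d/\epsilon$. Its value takes $O(d\log(2/\epsilon))$ bits. Moreover,
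\[
 |\mathsf Q_\epsilon x|\le2|x|,\qquad|\mathsf Q_\epsilon x-x|\le\epsilon\sqrt d+\epsilon|x|^2/\sqrt d .
\]
The updates are Lipschitz and all messages have fourth moment $O(d^2)$. Quantising every message therefore changes $\hat W$ by $O(\epsilon)$ in the norm $\|\cdot\|$. Since $b/d\to\infty$, we can let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:amp}}\label{app:amp}
\begin{proof}
Constants $C$ and $c$ depend only on $\pi,\alpha,\sigma$. The notation $o(1)$ refers to $d\to\infty$ with $m$ and $t$ fixed. A quantity is \emph{negligible} if $\lim_m\limsup_d|\cdot|=0$. Let $A$ and $y$ be the stacked designs and responses, and let each block have $n$ rows. In part (ii) we append fewer than $m$ unused rows if necessary.

\medskip\noindent\emph{Step 1: the Stein kernel.}
For $\gamma\ge0$ and $h\in\R$, let $\pi_{h,\gamma}(w)\propto\exp(\ell(w)+hw-\gamma w^2/2)$, and let $\eta_\gamma(h)$ be its mean. Its Stein kernel~\cite{Stein} is
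\[
 \tau_\gamma(w,h)=\frac1{\pi_{h,\gamma}(w)}\int_w^\infty(x-\eta_\gamma(h))\,\pi_{h,\gamma}(x)\,dx\ \ge0 .
\]
It is continuous, its mean under $\pi_{h,\gamma}$ is the variance of $\pi_{h,\gamma}$, and
\begin{equation}\label{eq:stein}
 \partial_w\tau_\gamma+\tau_\gamma\cdot(\ell'(w)+h-\gamma w)=\eta_\gamma(h)-w .
\end{equation}
Moreover, $\tau_\gamma\le C$. To see this, put $w_0=h/(c_0+\gamma)$. The logarithmic derivative of $\pi_{h,\gamma}$ is $-(c_0+\gamma)(w-w_0)+O(1)$ and has mean zero, so $|\eta_\gamma(h)-w_0|\le C$. For $w\ge w_0$,
\[
 \tau_\gamma(w,h)\le\int_0^\infty(w-w_0+x+C)\,e^{-c_0(w-w_0)x-c_0x^2/2+Cx}\,dx\le C' .
\]
For $w\le w_0$, integrate over $(-\infty,w]$ instead. Since $\eta_\gamma'$ is the variance of $\pi_{h,\gamma}$, the function $\eta_\gamma$ is Lipschitz.

\medskip\noindent\emph{Step 2: AMP and the enlarged protocol.}
Start from $h^0=0$ and $g^0=0$, and put
\begin{equation}\label{eq:amp}
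 x^t=\eta_{\gamma_t}(h^t),\qquad g^{t+1}=\frac{y-Ax^t+v_tg^t}{\sigma^2+v_t},\qquad h^{t+1}=A^\top g^{t+1}+\gamma_{t+1}x^t .
\end{equation}
We use the state evolution theorem of Bayati and Montanari \cite[Theorem~1 and Lemma~1]{BM} in the following form. For fixed $t$, the empirical law of the pairs $(W_i,h_i^t)$ converges to the law of $(W_1,\gamma_tW_1+\sqrt{\gamma_t}Z)$, and that of the entries of $g^t$ converges to $N(0,\gamma_t/\alpha)$. Both limits hold in probability, in the quadratic Wasserstein distance. In~\cite{BM} the coefficient of $g^t$ is an empirical average. Replacing it by its limit changes the iterates by $o(\sqrt d)$, because the recursion is Lipschitz.

Processor $j$ can compute its own block $g_j^t$ and broadcast $u_j^t=\mathsf Q_\epsilon(A_j^\top g_j^t)$ in round $t$. Everybody then uses $\sum_ju_j^t$ in place of $A^\top g^t$. As $\epsilon\to0$ the limits above are unaffected, and $\|W-x^t\|^2\to v_t$. This proves the upper bound in (i).

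For the lower bounds, recall that $\|A_j\|_\op\to1+\sqrt{\alpha/m}$ and $\|A\|_\op\to1+\sqrt\alpha$ in probability. It suffices to bound the risk conditionally on $\max_j\|\Lambda_j\|_\op\le2+\sqrt\alpha$, and we do so. Every vector below has Euclidean norm $O(\sqrt d)$ in every $L^p$, so events of vanishing probability can be ignored.

In part (i), enlarge the given protocol by appending $u_j^s$, with $\epsilon=1/d$, to the message of processor $j$ in each round $s$. The enlargement for part (ii) is described in Step~6. In both cases the new budget $b'$ is $o(d^2)$. Choose $\delta$ by Lemma~\ref{lem:pin} with $\delta_0=\sqrt{b'}/d$. Since $\delta\to0$, we have $\|R_j-A_j^\top z_j/\sigma\|=o(1)$. Put
\[
 \beta_j=\frac1d\tr(A_j^\top A_j)\le\frac Cm,\qquad K_j=A_j^\top A_j-\beta_jI .
\]
For matrices $G,G'$ of bounded operator norm that depend on $(W,U,M)$, Lemmas~\ref{lem:dec} and~\ref{lem:pin} give
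\begin{equation}\label{eq:free}
 \E\tr(K_j\,G\,\nabla S_k\,G')=O\big(\sqrt{b'/\delta_0}\big)=o(d)\qquad\text{for all }j,k .
\end{equation}
With $u_j^0=0$, define
\[
 \mathcal E_t=\sum_j\|S_j^t-u_j^t\|^2,\qquad D^t=S^t-(h^t-\gamma_tW),\qquad\tau=\mathrm{diag}\big(\tau_{\gamma_t}(W_i,h_i^t)\big)_{i\le d}.
\]

\medskip\noindent\emph{Step 3: from scores to the risk.}
Suppose that $\mathcal E_t$ is negligible. We have $\sum_j\|u_j^t\|^2\le(1+\sqrt{\alpha/m})^2\gamma_t+o(1)$. Hence $\|S^t\|^2=\sum_j\|S_j^t\|^2$ is at most $\gamma_t$ plus a negligible term. State evolution gives $\|h^t-\gamma_tW\|^2\to\gamma_t$. Together with~\eqref{eq:ibp1}, it also gives
\[
 \E\langle S^t,h^t-\gamma_tW\rangle=\gamma_td-\E\langle\ell'(W),h^t-\gamma_tW\rangle=\gamma_td+o(d).
\]
Expanding $\|D^t\|^2$ shows that it is negligible. So is $\|S^t\|^2-\gamma_t$.

Now let $M$ be any transcript extending $M^t$. Apply~\eqref{eq:ibp1} to $\tau\phi(U,M)$, for an arbitrary bounded vector $\phi$, and use~\eqref{eq:stein}. This gives $\E[W-x^t\mid U,M]=\E[\tau(D^t+S-S^t)\mid U,M]$. Every estimator based on $M$ therefore satisfies
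\begin{equation}\label{eq:risk}
 \|W-\hat W\|^2\ge\|W-x^t\|^2-\big\|\E[W-x^t\mid U,M]\big\|^2\ge v_t-C\|D^t+S-S^t\|^2-o(1).
\end{equation}

\medskip\noindent\emph{Step 4: the effect of one processor.}
Let $M$ extend $M^t$ and contain $u_j^{t+1}$. Put $\Delta=S_{-j}-S_{-j}^t$ and
\[
 e_j=(A_j\tau A_j^\top-v_tI)(z_j/\sigma-g_j^t)+A_j\tau(D^t-S_j^t+u_j^t).
\]
We claim that
\begin{equation}\label{eq:step}
 \|S_j-u_j^{t+1}\|^2\le C\big(\|A_j\tau\Delta\|^2+\|e_j\|^2+m^{-2}\big)+o(1).
\end{equation}
Let $\Phi=S_j-u_j^{t+1}$. Apply~\eqref{eq:ibp2} to the field $\tau K_j\Phi$. By~\eqref{eq:stein} and~\eqref{eq:free},
\[
 \E\langle Q,K_j\Phi\rangle=-\E\tr(\tau K_j\nabla S_j)=o(d),\qquad Q=x^t-W+\tau\big(D^t+\Delta-S_j^t+R_j\big).
\]
By Lemma~\ref{lem:score}(a) and $\sum_k\|R_k\|^2\le C$, we have $\|Q\|\le C+o(1)$. Since $\beta_j\le C/m$,
\begin{equation}\label{eq:AQ}
 \tfrac1d\big|\E\langle A_jQ,A_j\Phi\rangle\big|\le C\|\Phi\|/m+o(1).
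\end{equation}
On the other hand, \eqref{eq:amp} gives
\[
 A_j(x^t-W)+v_t(z_j/\sigma-g_j^t)=(\sigma^2+v_t)(z_j/\sigma-g_j^{t+1}).
\]
Up to an error of norm $o(1)$, we have $R_j-u_j^t=A_j^\top(z_j/\sigma-g_j^t)$, and hence
\[
 A_jQ=(\sigma^2+v_t)(z_j/\sigma-g_j^{t+1})+e_j+A_j\tau\Delta .
\]
Finally, $\Phi$ and $u_j^{t+1}$ are functions of $(W,U,M)$, so Lemma~\ref{lem:score}(a) gives
\[
 \E\langle z_j/\sigma-g_j^{t+1},A_j\Phi\rangle=\E\langle R_j-u_j^{t+1},\Phi\rangle+o(d)=d\|\Phi\|^2+o(d).
\]
Substitution in~\eqref{eq:AQ} yields $\sigma^2\|\Phi\|^2\le C\|\Phi\|(\|A_j\tau\Delta\|+\|e_j\|+1/m)+o(1)$. This proves~\eqref{eq:step}.

\medskip\noindent\emph{Step 5: parallel rounds.}
We show that $\sum_j\|e_j\|^2$ is negligible whenever $\mathcal E_t$ is. The second terms of the $e_j$ contribute at most $C\|A\tau D^t\|^2+C\mathcal E_t$, which is negligible by Step~3.

For the first terms, fix $0<\varepsilon<1$. Let $\Theta$ be a deterministic diagonal matrix with entries in $[0,C]$. Bernstein's inequality and a $1/4$-net of the unit sphere in $\R^n$ give, for the unconditioned design and large $m$,
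\[
 \mathbb P\big(\|A_j\Theta A_j^\top-\tfrac{\tr\Theta}dI\|_\op>\varepsilon\big)\le2\cdot9^ne^{-2c\varepsilon^2d}\le2e^{-c\varepsilon^2d}.
\]
These diagonal matrices have an $\varepsilon$-net in operator norm with $(1+C/\varepsilon)^d$ elements, and the blocks $A_j$ are independent. A union bound yields a number $m_0(\varepsilon)$, independent of $m$, with the following property. With probability tending to one, for every such $\Theta$, at most $m_0$ indices $j$ have $\|A_j\Theta A_j^\top-\frac{\tr\Theta}dI\|_\op>C\varepsilon$.

We apply this to $\Theta=\tau$, for which $\frac1d\tr\tau\to v_t$ by state evolution. The good indices contribute at most $C\varepsilon^2+o(1)$. The bad indices cover at most a fraction $m_0/m$ of the entries of $z$ and $g^t$. Their contribution is negligible, because the empirical laws of these entries converge in the quadratic Wasserstein distance to laws that do not depend on $m$. As $\varepsilon$ is arbitrary, $\sum_j\|e_j\|^2$ is negligible.

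Now $\mathcal E_0=0$. Apply~\eqref{eq:step} to $M^t$ followed by the next message of processor $j$, for which $\Delta=0$. Summing over $j$ shows that $\mathcal E_{t+1}$ is negligible if $\mathcal E_t$ is. Part (i) follows from~\eqref{eq:risk} with $M=M^t$.

We record one more consequence. By Lemma~\ref{lem:score}(b), $\sum_j\|S_j^{t+1}-S_j^t\|^2=\|S^{t+1}\|^2-\|S^t\|^2$. Step~3 then shows that
\begin{equation}\label{eq:incr}
 \sum_j\|u_j^{t+1}-u_j^t\|^2-(\gamma_{t+1}-\gamma_t)\quad\text{is negligible.}
\end{equation}
This statement concerns AMP alone and does not depend on the protocol.

\medskip\noindent\emph{Step 6: streaming.}
Fix $t$. The enlarged protocol first runs $t$ parallel rounds of AMP. It then simulates the $p$ passes of the algorithm, and processor $j$ appends $u_j^{t+1}$ to its messages. By Steps~3 and~5, the quantities $\mathcal E_t$, $\|D^t\|$ and $\sum_j\|e_j\|^2$ are negligible.

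At any later stage, put $\Delta_k=S_k-S_k^t$ and $\Sigma=\sum_k\|\Delta_k\|^2=\|S-S^t\|^2$. Suppose that $j$ speaks next, and let $\Delta=\sum_{k\ne j}\Delta_k$. Using Lemma~\ref{lem:score}(b), then~\eqref{eq:free}, and then Lemma~\ref{lem:score}(b) again,
\[
 \E|A_j\tau\Delta|^2=-\E\tr\big(A_j^\top A_j\,\tau(\nabla\Delta)\tau\big)=-\E\big[\beta_j\tr(\tau(\nabla\Delta)\tau)\big]+o(d)=\E\big[\beta_j|\tau\Delta|^2\big]+o(d).
\]
Thus $\|A_j\tau\Delta\|^2\le C\Sigma/m+o(1)$. By~\eqref{eq:step} and the triangle inequality, the message of $j$ raises $\Sigma$ to at most
\[
 \Big(1+\frac Cm\Big)\Sigma+C\Big(\|e_j\|^2+m^{-2}+\|u_j^{t+1}-u_j^t\|^2+\|S_j^t-u_j^t\|^2\Big)+o(1).
\]
Iterate over the $pm$ messages, starting from $\Sigma=0$, and use~\eqref{eq:incr}. The final value of $\Sigma$ is at most $Cpe^{Cp}(\gamma_{t+1}-\gamma_t)$ plus a negligible term. The risk of the algorithm depends on neither $m$ nor $t$. By~\eqref{eq:risk}, its lower limit is therefore at least $v_t-Cpe^{Cp}(\gamma_{t+1}-\gamma_t)$ for every $t$. Letting $t\to\infty$ proves (ii).
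\end{proof}

\section{Computations for Section~\ref{sec:ex}}\label{app:ex}
\subsection{Corollary~\ref{cor:two}}
Here $H_j=LP_j$, where $P_j$ is a projection of rank $n$, so $\Psi_j(a)=aL/(2a+L)$. The quantity $a_t=1/r_t$ satisfies $a_0=1$ and
\[
 a_{t+1}=\frac{(1+L)a_t+\kappa}{a_t+1+L},\qquad\text{that is,}\qquad\frac{\sqrt\kappa-a_{t+1}}{\sqrt\kappa+a_{t+1}}=q^2\,\frac{\sqrt\kappa-a_t}{\sqrt\kappa+a_t}.
\]
This gives~\eqref{eq:two}, and hence $r_t\ge(1+2q^{2t+1})/\sqrt\kappa$.

Next we bound the centralised risk $\|W-w^\star\|^2=\frac1d\E\tr(I+LP_1+LP_2)^{-1}$. Let $\varphi_1/2,\dots,\varphi_n/2$ be the principal angles between the two subspaces, and put $c_i=\cos\varphi_i$. The $\varphi_i$ have joint density proportional to $\prod_{i<l}|c_i-c_l|$ on $[0,\pi]^n$ \cite{James}. The eigenvalues of $P_1+P_2$ are $1\pm\cos(\varphi_i/2)$. With $x=2(1+L)^2/L^2-1$, it follows that
\[
 \tr(I+LP_1+LP_2)^{-1}=\frac2{\sqrt\kappa}\sum_ik_i,\qquad k_i=\frac{\sqrt{x^2-1}}{x-c_i}.
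\]
Put $\lambda=x/\sqrt{x^2-1}\le\sqrt\kappa$. The function $\sin\varphi_i/(x-c_i)$ vanishes at both endpoints and has derivative $k_i^2-\lambda k_i$. Integrating by parts in each $\varphi_i$ and summing gives
\[
 \E\sum_i(k_i^2-\lambda k_i)=\frac12\,\E\sum_{i\ne l}(1-k_ik_l).
\]
Hence $\bar k=\E\sum_ik_i$ satisfies $\bar k^2\le n^2+2\lambda\bar k$, so that $\bar k\le n+2\lambda$. Thus $\|W-w^\star\|^2\le\kappa^{-1/2}+4/d$. Since $\|\hat W-w^\star\|^2=\|\hat W-W\|^2-\|W-w^\star\|^2$, inequality~\eqref{eq:opt} follows from~\eqref{eq:main} with $r_t\le1$ and $L\le\kappa/2$.

Suppose now that $t<\frac16\sqrt\kappa\log(1/\varepsilon)$, which implies $t\le1/\varepsilon$. Since $\log(1/q)\le3/\sqrt\kappa$, we have $q^{2t+1}\ge\varepsilon^{3/2}\ge\varepsilon^2\sqrt\kappa$. By~\eqref{eq:opt}, accuracy $\varepsilon$ requires $50\varepsilon^{-10/3}(b/d^2)^{1/3}\ge\varepsilon^2$, which is the stated bound on $b$. For a streaming algorithm, take $t=2p$ and $b=pb_0$, and use $p\le1/\varepsilon$.

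\subsection{Corollary~\ref{cor:sgd}}
Cut the stream into $m$ blocks of $\beta d$ rows, where $\beta\to\alpha/m$. With probability tending to one, $\|\Lambda_j\|_\op^2\le\lambda_m=(1+2\sqrt{\alpha/m})^2$ for all $j$. Apply Theorem~\ref{thm:gauss} conditionally on such $\Lambda_j$. For the sequential schedule, \eqref{eq:rec} reads $r_s=\mu_s(1/r_{s-1})$. Therefore $r_0=1$ and
\[
 r_s\ge r_{s-1}-\beta\,\frac{r_{s-1}^2}{r_{s-1}+\sigma^2/\lambda_m}.
\]
As $m\to\infty$, the corresponding recursion with equality converges to the solution of $v'=-v^2/(v+\sigma^2)$, $v(0)=1$. At time $\alpha$ this solution satisfies~\eqref{eq:sgd}.

Conversely, let $(a_k,y_k)$ be the $k$th row. Put $w_0=0$ and $w_k=w_{k-1}+c_ka_k(y_k-\langle a_k,w_{k-1}\rangle)$. The error $\rho_k=\|w_k-W\|^2$ satisfies
\[
 \rho_k=\rho_{k-1}-\frac1d\Big(2c_k\rho_{k-1}-c_k^2\big[(1+2/d)\rho_{k-1}+\sigma^2\big]\Big).
\]
With $c_k=\rho_{k-1}/[(1+2/d)\rho_{k-1}+\sigma^2]$, this is an Euler scheme for the same differential equation. Each step is non-expansive in mean square, and all coordinates stay in $[-d^2,d^2]$ with probability tending to one. We may therefore round them to multiples of $d^{-2}$ and output $0$ on overflow. This takes $O(d\log d)$ bits.

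\subsection{Corollary~\ref{cor:hard}}
A uniform sign has least mean square error $1-\E\tanh(\gamma+\sqrt\gamma Z)\ge1-\tanh\gamma$, because $\tanh(\gamma+x)+\tanh(\gamma-x)\le2\tanh\gamma$. Revealing the Gaussian component of $W_1$ gives
\[
 \mmse(1/2)\ge(1-\nu^2)\big(1-\tanh(1/2)\big)>1/2 .
\]
With $\alpha=1/4$, induction shows that $\gamma_t\le1/2$ for all $t$. Hence $v_\infty\ge1/2$, and Theorem~\ref{thm:amp}(ii) applies.

For the centralised risk, let $\chi\in\{\pm1\}^d$ be the vector of signs, and let $\hat\chi$ minimise $|y-Ax|$ over $x\in\{\pm1\}^d$. With probability tending to one,
\[
 |A(\hat\chi-\chi)|\le2|y-A\chi|\le C(\nu+\sigma)\sqrt d .
\]
For fixed $x\ne0$, the chi-square lower tail gives $\mathbb P(|Ax|\le c|x|)\le(Cc)^N$. For a small absolute constant $c$, a union bound shows that $|Ax|\ge c|x|$ for all $x\in\{0,\pm2\}^d$, with probability tending to one. Therefore $\|\hat\chi-W\|^2\le C(\nu^2+\sigma^2)+o(1)$.

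\begin{thebibliography}{99}
\bibitem{XR} A.~Xu and M.~Raginsky, ``Information-theoretic lower bounds on Bayes risk in decentralized estimation,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, 2017.
\bibitem{EVG} A.~R. Esposito, A.~Vandenbroucque, and M.~Gastpar, ``Lower bounds on the Bayesian risk via information measures,'' arXiv:2303.12497, 2023.
\bibitem{ZDJW} Y.~Zhang, J.~Duchi, M.~I. Jordan, and M.~J. Wainwright, ``Information-theoretic lower bounds for distributed statistical estimation with communication constraints,'' in \emph{NeurIPS}, 2013.
\bibitem{Shamir} O.~Shamir, ``Fundamental limits of online and distributed algorithms for statistical learning and estimation,'' in \emph{NeurIPS}, 2014.
\bibitem{BGMNW} M.~Braverman, A.~Garg, T.~Ma, H.~L. Nguyen, and D.~P. Woodruff, ``Communication lower bounds for statistical estimation problems via a distributed data processing inequality,'' in \emph{STOC}, 2016.
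\bibitem{Esposito} A.~R. Esposito, ``Minimax quantile bounds via information measures,'' arXiv:2608.20857, 2026.
\bibitem{BHO} L.~P. Barnes, Y.~Han, and A.~\"Ozg\"ur, ``Lower bounds for learning distributions under communication constraints via Fisher information,'' \emph{J. Mach. Learn. Res.}, vol.~21, 2020.
\bibitem{AS} Y.~Arjevani and O.~Shamir, ``Communication complexity of distributed convex learning and optimization,'' in \emph{NeurIPS}, 2015.
\bibitem{SER} M.~Simchowitz, A.~El~Alaoui, and B.~Recht, ``Tight query complexity lower bounds for PCA via finite sample deformed Wigner law,'' in \emph{STOC}, 2018.
\bibitem{BHSW} M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth, ``The gradient complexity of linear regression,'' in \emph{COLT}, 2020.
\bibitem{CMW} M.~Celentano, A.~Montanari, and Y.~Wu, ``The estimation error of general first order methods,'' in \emph{COLT}, 2020.
\bibitem{SSV} V.~Sharan, A.~Sidford, and G.~Valiant, ``Memory-sample tradeoffs for linear regression with small error,'' in \emph{STOC}, 2019.
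\bibitem{DKS} Y.~Dagan, G.~Kur, and O.~Shamir, ``Space lower bounds for linear prediction in the streaming model,'' in \emph{COLT}, 2019.
\bibitem{VWW} S.~S. Vempala, R.~Wang, and D.~P. Woodruff, ``The communication complexity of optimization,'' in \emph{SODA}, 2020.
\bibitem{DH} R.~Dudeja and D.~Hsu, ``Statistical-computational trade-offs in tensor PCA and related problems via communication complexity,''\emph{ Ann. Statist.}, vol.~52, 2024.
\bibitem{Minka} T.~P. Minka, ``Expectation propagation for approximate Bayesian inference,'' in \emph{UAI}, 2001.
\bibitem{VAMP} S.~Rangan, P.~Schniter, and A.~K. Fletcher, ``Vector approximate message passing,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, 2019.
\bibitem{BM} M.~Bayati and A.~Montanari, ``The dynamics of message passing on dense graphs, with applications to compressed sensing,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, 2011.
\bibitem{Montanari} A.~Montanari, ``Estimating random variables from random sparse observations,'' \emph{Eur. Trans. Telecommun.}, vol.~19, 2008.
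\bibitem{Eldan} R.~Eldan, ``Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation,'' \emph{Probab. Theory Related Fields}, vol.~176, 2020.
\bibitem{GSTW} U.~Girish, M.~Sinha, A.~Tal, and K.~Wu, ``Fourier growth of communication protocols for XOR functions,'' in \emph{FOCS}, 2023.
\bibitem{MKTZ} A.~Manoel, F.~Krzakala, E.~W. Tramel, and L.~Zdeborov\'a, ``Streaming Bayesian inference: theoretical limits and mini-batch approximate message-passing,'' in \emph{Allerton Conference}, 2017.
\bibitem{Meckes} E.~S. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.
\bibitem{CS} B.~Collins and P.~\'Sniady, ``Integration with respect to the Haar measure on unitary, orthogonal and symplectic group,'' \emph{Commun. Math. Phys.}, vol.~264, 2006.
\bibitem{Stein} C.~Stein, \emph{Approximate Computation of Expectations}. Institute of Mathematical Statistics, 1986.
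\bibitem{James} A.~T. James, ``Normal multivariate analysis and the orthogonal group,'' \emph{Ann. Math. Statist.}, vol.~25, 1954.
\end{thebibliography}
\end{document}
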